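\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ints}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ip}{\mathfrak{p}}
\newcommand{\Ig}{\mathfrak{g}}
\newcommand{\Id}{\mathfrak{d}}
\newcommand{\Iq}{\mathfrak{q}}
\newcommand{\Imax}{\mathfrak{m}}
\newcommand{\mat}[4]{\begin{bmatrix} #1 & #2 \\ #3 & #4\end{bmatrix}}
\newcommand{\smat}[4]{\left[\begin{smallmatrix} #1 & #2 \\ #3 & #4\end{smallmatrix}\right]}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\hs}[2]{\langle #1,#2\rangle}
\renewcommand{\mod}{\mathrel{\mathrm{mod}}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}\ }
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Elem}{E}
\DeclareMathOperator{\SR}{\mathsf{SR}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
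\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{assump}[equation]{Assumption}
\newtheorem{rem}[equation]{Remark}
\newtheorem{eg}[equation]{Example}

\title[Sharp bounded generation of $\SL(n,A)$]{Sharp bounded generation of $\SL(n,A)$\\ over subrings of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a subring of a number field~$K$. When $A$ has infinitely many units, we determine the least~$r$ such that every element of the elementary subgroup of $\SL(2,A)$ is a product of $r$ elementary matrices. It is always $4$, $5$, or~$6$. For a ring of $S$-integers, it is $6$ if $K$ is totally imaginary and $S$ has no finite place, and $5$ otherwise. No form of the Riemann Hypothesis is used.

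For $n \ge 3$ and every~$A$, we show that $\frac12(3n^2-n)+9$ elementary matrices suffice, and that the optimal number is $n^2 + O(n\log^2 n)$, uniformly in~$A$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Elem(n,A)$ be the subgroup of $\SL(n,A)$ generated by the elementary matrices. This paper is about the size of the following invariant.

\begin{defn}
The \emph{elementary width} $w(n,A)$ is the least~$r$ such that every element of $\Elem(n,A)$ is a product of $\le r$ elementary matrices. (It is $\infty$ if no such~$r$ exists.)
\end{defn}

A theorem of D.~Carter, G.~Keller, and E.~Paige, published in an account by D.~W.~Morris \cite[Thm.~1.2]{Mo}, concerns an order~$B$ in a number field of degree~$k$, or a localization of one. If $n \ge 3$, or $B$ has infinitely many units, then $w(n,B)$ is bounded in terms of $n$ and~$k$. The bound comes from a compactness argument and is not explicit. We find the exact value for $n = 2$, and the leading term for large~$n$. The most familiar case is the following.

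\begin{thm} \label{MainS}
Suppose
\begin{itemize}
\item $K$ is a number field,
\item $S$ is a finite set of places of~$K$ that contains the archimedean ones, and
\item the ring $\ints_S$ of $S$-integers has infinitely many units.
\end{itemize}
Then $\SL(2,\ints_S) = \Elem(2,\ints_S)$, and
$$ w(2,\ints_S) = \begin{cases} 6 & \text{if every place in $S$ is complex,} \\ 5 & \text{otherwise.} \end{cases} $$
\end{thm}

\begin{rem}
The equality $\SL(2,\ints_S) = \Elem(2,\ints_S)$ is Vaserstein's \cite{Va}. The following was known about the width.
\begin{enumerate}
\item Morgan, Rapinchuk, and Sury \cite{MRS} proved $w(2,\ints_S) \le 9$. Jordan and Zaytman \cite{JZ} lowered this to~$8$ when $S$ contains a real or finite place. A general bound of~$7$, due to Kunyavski\u\i, Morris, and Rapinchuk, is announced in \cite{KPV2}. (It is listed there as in preparation, and we have not seen the proof.)
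\item Under a Generalized Riemann Hypothesis, the division chains of Cooke and Weinberger \cite{CW} give the bound $5$ if $S$ contains a real place, $6$ if it contains a finite place, and $7$ in general \cite[Thm.~1.3]{JZ}. Theorem~\ref{MainS} is therefore stronger than the conditional results in two of the three cases.
\item The bound~$5$ was proved unconditionally for $\ZZ[1/p]$ by Vsemirnov \cite{Vs}.
\item For examples in which four factors are not enough, see \cite{VSS} and \cite[Prop.~5.1]{MRS}. Cooke and Weinberger gave an example over a totally imaginary quartic field in which five are not enough (see the discussion in \cite{KPV1}).
\end{enumerate}
\end{rem}

The answer for an arbitrary subring involves one more invariant.

\begin{defn} \label{nuDefn}
An \emph{imaginary order} is an order~$A$ in a totally imaginary number field~$K$. Let $\mu$ be the group of roots of unity in~$K$, and let $(\ ,\ )_v$ be the Hilbert symbol of order~$\#\mu$ at the place~$v$. We write $\nu(A)$ for the subgroup of~$\mu$ generated by the products $\prod_v (x_v,y_v)_v$, where $x$ and~$y$ are units of the profinite completion $\widehat A \subseteq \prod_{v \nmid \infty} \ints_v$.
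\end{defn}

Recall that $A$ satisfies the stable range condition $\SR_1$ if $b + aA$ contains a unit whenever $aA + bA = A$. Orders never do, but semilocal rings do.

\begin{thm} \label{Main2}
If $A$ is a subring of a number field, and $A$ has infinitely many units, then
$$ w(2,A) = \begin{cases}
4 & \text{if $A$ satisfies $\SR_1$,} \\
6 & \text{if $A$ is an imaginary order and $\nu(A) \neq 1$,} \\
5 & \text{in all other cases.}
\end{cases} $$
\end{thm}

An assumption on the units is needed here, because $w(2,\ZZ) = \infty$. In higher rank there is no such restriction.

\begin{thm} \label{Main3}
Let $A$ be any subring of a number field, and let $n \ge 3$. Then:
\begin{enumerate}
\item \label{Main3-explicit}
$w(n,A) \le \frac12(3n^2-n) + 9$. The constant~$9$ can be replaced with~$8$ if $A$ is not an imaginary order, and with~$1$ if $A$ has infinitely many units. In particular, $w(3,\ZZ) \le 20$.
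\item \label{Main3-asymp}
$n^2 - 1 \le w(n,A) \le n^2 + C n (\log n)^2$, where $C$ is an absolute constant.
\end{enumerate}
\end{thm}

\begin{rem} \
\begin{enumerate}
\item Morris \cite[\S1]{Mo} asks for a proof of bounded generation over arbitrary subrings, which Carter, Keller, and Paige had asserted. Theorems~\ref{Main2} and~\ref{Main3} provide one, with bounds that do not depend on the field.
\item Carter and Keller \cite{CK2} proved $w(3,\ZZ) \le 48$. Nica \cite{Ni} improved this to~$37$, and asked for a further reduction. For rings of integers, the bound in \cite{CK1} depends on the discriminant. Bounds depending only on~$n$ appear in \cite{Tr,KPV2}, but they are not explicit for imaginary quadratic fields. The explicit bounds in \cite{CK1,CK2,Ni} all have leading term $\frac32 n^2$.
\item We do not determine $w(n,A)$ exactly for any $n \ge 3$, and we do not claim that the constants in (\ref{Main3-explicit}) or the error term in~(\ref{Main3-asymp}) are optimal.
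\item In the situation of either theorem, the proof shows that $\SL(n,A)/\Elem(n,A)$ is isomorphic to $\mu/\nu(A)$ if $A$ is an imaginary order, and is trivial otherwise (see \ref{Index}). Descriptions of this kind are known from the congruence subgroup problem and from $K$-theory; cf.\ \cite{BMS,Va,Li,Ol}.
\end{enumerate}
\end{rem}

Here is the idea of the proof for $n = 2$. A matrix with first row $(a,b)$ is a product of five elementary matrices if there is a chain of column operations
$$ (a,b) \to (a',b) \to (a',b') \to (1,b') \to (1,0) .$$
The approach through Artin's conjecture makes $a'$ a prime and $b'$ a unit. We take instead
$$ a' = g^k \qquad\text{and}\qquad b' = u^j d ,$$
where $u$ is a unit of infinite order, and $g$ and~$d$ are primes. The choices are made in the following order.
\begin{enumerate}
\item Choose a prime $g \equiv a \mod b$ of degree one. The powers of~$u$ are dense in an open subgroup of the $g$-adic units. So a \emph{single} congruence condition on~$d$ makes $u^j d \equiv b \mod g^k$ solvable for \emph{every}~$k$.
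\item Choose $d$ subject to this condition, so that the orders of~$g$ modulo~$b$ and modulo~$d$ are relatively prime.
\item Choose $k$ with $g^k \equiv a \mod b$ and $g^k \equiv 1 \mod d$. Finally, choose~$j$.
\end{enumerate}
The only obstruction to the second step is power reciprocity. A real or finite place in~$S$ absorbs it. For an imaginary order, one extra operation removes it (for matrices in $\Elem(2,A)$), and that operation cannot be avoided when $\nu(A) \ne 1$.

\begin{rem}
Several ingredients are borrowed. The use of degree-one primes together with the $p$-adic closure of the powers of a unit, and the control of multiplicative orders by Kummer theory, come from \cite{MRS}. Moduli with relatively prime orders, and the use of powers of a $2 \times 2$ matrix, go back to \cite{CK1,CK2}. Absorbing reciprocity at a noncomplex place is a device of \cite{BMS}, also used in \cite{JZ}. Lemma~\ref{Swindle} is a variant of Nica's swindle \cite{Ni}, and Lemma~\ref{Packing} is the standard packing property of the butterfly network \cite{Le}.
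\end{rem}

\section{Preliminaries}

\begin{assump}
Throughout,
\begin{itemize}
\item $K$ is a number field, with ring of integers~$\ints$,
\item $\mu$ is the group of roots of unity in~$K$, and $m = \#\mu$, and
\item $A$ is a subring of~$K$ (containing~$1$) whose fraction field is~$K$.
\end{itemize}
\end{assump}

\subsection{Notation}
We write $E_{ij}(x)$ for an elementary matrix, and $\EE_{ij} = \{\, E_{ij}(x) \mid x \in A \,\}$. An \emph{operation} is multiplication by an elementary matrix on the left or on the right. A vector is \emph{unimodular} if its entries generate the unit ideal. The congruence $x \equiv y \mod q$ means $x - y \in qA$.

\begin{lem} \label{Chains}
Let $M \in \SL(2,A)$ have first row $(a,b)$.
\begin{enumerate}
\item \label{Chains-4}
$M \in \EE_{21}\EE_{12}\EE_{21}\EE_{12}$ if and only if there is $b' \in A$ with $b' \equiv b \mod a$ and $a \equiv 1 \mod b'$.
\item \label{Chains-5}
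$M \in \EE_{21}\EE_{12}\EE_{21}\EE_{12}\EE_{21}$ if and only if there are $a',b' \in A$ with
$$ a' \equiv a \mod b, \qquad b' \equiv b \mod a', \qquad a' \equiv 1 \mod b' .$$
\end{enumerate}
\end{lem}

\begin{proof}
The matrices with first row $(1,0)$ are the elements of~$\EE_{21}$. The congruences say exactly that $(a,b) \to (a',b) \to (a',b') \to (1,b') \to (1,0)$ is a chain of column operations, with $a' = a$ in~(\ref{Chains-4}).
\end{proof}

\begin{rem} \label{Flip}
A product of $\le r$ elementary $2 \times 2$ matrices lies in one of the two alternating products $\EE_{21}\EE_{12}\cdots$ and $\EE_{12}\EE_{21}\cdots$ of length~$r$. The automorphism $\smat abcd \mapsto \smat dcba$ interchanges these two sets.
\end{rem}

\subsection{Subrings of number fields}
The ring $\widetilde A = A\ints$ lies between $\ints$ and~$K$, so it is $\ints_S$ for some set~$S$ of places that contains the archimedean ones. The set~$S$ is finite if $A$ is finitely generated. Since $\QQ A = K$, the subring $A \cap \ints$ has finite index in~$\ints$. Fix a positive integer~$f$, divisible by~$m$, with $f\ints \subseteq A$. Then $f \widetilde A \subseteq A$.

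For nonzero $q \in A$, we have $qf\widetilde A \subseteq qA$, so $A/qA$ is finite. Also, if $A$ has infinitely many units, then it has one of infinite order, because $\mu$ is finite.

\begin{rem} \label{FinGen}
Any finite subset of~$A$ lies in a finitely generated subring $A' \supseteq A \cap \ints$. If $A$ has infinitely many units, or is not an imaginary order, we can choose $A'$ to have the same property. Since orders are finitely generated, it is enough to prove our upper bounds for finitely generated rings.
\end{rem}

The next lemma is standard (cf.\ \cite{CK1}).

\begin{lem} \label{Stable} Let $n \ge 3$.
\begin{enumerate}
\item \label{Stable-1}
If $q \neq 0$ and $qA + aA + I = A$, where $I$ is an ideal, then $a + I$ contains an element that is invertible modulo~$q$.
\item \label{Stable-vector}
Any prescribed entry of a unimodular vector of length~$n$ can be made equal to~$1$ by $\le n$ operations.
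\item \label{Stable-matrix}
Any element of $\SL(n,A)$ can be brought to the form $N \oplus 1$, with $N \in \SL(n-1,A)$, by $\le 3n-2$ operations.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{Stable-1}) The finite ring $A/qA$ is a product of local rings, and the assertion is clear in each factor.

(\ref{Stable-vector}) Say the entry is the last one of $(x_1,\ldots,x_n)$. If $x_i \ne 0$ for some $i < n$, choose $j < n$ with $j \ne i$. By~(\ref{Stable-1}), $n-2$ operations make $x_j$ invertible modulo~$x_i$, and two more make $x_n = 1$. If there is no such~$i$, then $x_n$ is a unit, and two operations suffice.

(\ref{Stable-matrix}) Apply~(\ref{Stable-vector}) to the last row, and then clear the last row and column.
\end{proof}

\subsection{Hilbert symbols}
We use the following facts about the symbols $(\ ,\ )_v \colon K_v^\times \times K_v^\times \to \mu$ of order~$m$ (see \cite[Appendix]{BMS} or \cite[Chaps.~V, VI]{Ne}).
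\begin{itemize}
\item The symbol is bimultiplicative and antisymmetric, and $(x,1-x)_v = 1$.
\item It is trivial if $v$ is complex. Otherwise, there is some~$x$ with $(x,K_v^\times)_v = \mu$.
\item Suppose $v$ is finite, $v \nmid m$, and $x$ is a unit at~$v$. Then $(x,y)_v$ depends only on $\ord_v y$ and the residue of~$x$. It is $1$ if $\ord_v y = 0$. If $\ord_v y = 1$, it takes every value in~$\mu$ as $x$ varies.
\item For $x \in K^\times$, the Artin symbol of an idele~$\delta$ fixes $x^{1/m}$ if and only if $\prod_v (x,\delta_v)_v = 1$. In particular, $\prod_v (x,y)_v = 1$ for all $x,y \in K^\times$.
\end{itemize}

\begin{notation} \label{LocalNotn}
Assume $A$ is finitely generated. Let
\begin{itemize}
\item $T$ be the union of~$S$ and the set of places that divide~$f$,
\item $K_T = \prod_{v \in T} K_v$, and $\hs xy = \prod_{v \in T} (x_v,y_v)_v$ for $x,y \in K_T^\times$,
\item $A_f$ be the closure of~$A$ in $\prod_{v \in T \smallsetminus S} \ints_v$,
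\item $R = \prod_{v \in S} K_v \times A_f$, and $U = R^\times$.
\end{itemize}
\end{notation}

The ring $A_f$ is the inverse image of $A/f\widetilde A$ under $\prod_{v \in T \smallsetminus S} \ints_v \to \widetilde A/f\widetilde A$. Hence $R$ is open in~$K_T$, the group $U$ is open in~$K_T^\times$, and
\begin{equation} \label{Member}
A = \{\, x \in K \mid \text{$x \in R$, and $x$ is integral at every $v \notin T$} \,\} .
\end{equation}
By lifting idempotents, $R$ is a finite product of local rings, which correspond to the parts of a partition of~$T$. In particular, $U \cap (a + bR) \ne \emptyset$ for every unimodular pair $(a,b)$: in each local factor, either $a$ or $a+b$ is a unit.

For a unimodular pair $(a,b)$ with $b \neq 0$, define the power residue symbol
$$ \leg ab = \prod_{v \notin T,\ v \mid b} (a,b)_v .$$
It is multiplicative in each variable, and depends only on $b$ and the class of $a$ modulo~$b$. The product formula gives the reciprocity law
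\begin{equation} \label{Recip}
\leg ba = \hs ab \leg ab \qquad \text{if $ab \neq 0$.}
\end{equation}

\section{The choice of two primes}

\subsection{Primes with prescribed local behavior}

\begin{defn}
Let $T'$ be a finite set of places that contains the archimedean ones. We say $x \in K^\times$ is \emph{prime outside~$T'$, at~$\Ip$,} if $\Ip \notin T'$, $\ord_\Ip x = 1$, and $\ord_v x = 0$ for all other $v \notin T'$.
\end{defn}

We normalize the Artin map so that uniformizers go to Frobenius elements. The following is the usual idelic form of Dirichlet's Theorem.

\begin{lem} \label{Dirichlet}
Let $\delta \in \prod_{v \in T'} K_v^\times$, and let $V_v$ be an open subgroup of~$K_v^\times$, for each $v \in T'$. Let $\sigma \in \Gal(K^{\mathrm{ab}}/K)$ be the Artin symbol of the idele~$\delta^{-1}$. There is a finite abelian extension $H/K$, unramified outside~$T'$, with the following property. If $\Ip \notin T'$ has Frobenius element $\sigma|_H$, then some $x \in K^\times$ is prime outside~$T'$, at~$\Ip$, and satisfies $x \in \delta_v V_v$ for all $v \in T'$.
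\end{lem}

\begin{proof}
Put $V = \prod_{v \in T'} V_v \times \prod_{v \notin T'} \ints_v^\times$, and let $H$ be the class field of $K^\times V$. If $\pi$ is a uniformizer at~$\Ip$, then the hypothesis on~$\Ip$ says $\pi\delta \in K^\times V$. So $\pi \delta V$ contains an element~$x$ of~$K^\times$.
\end{proof}

\begin{lem} \label{FirstPrime}
Suppose
\begin{itemize}
\item $A$ is finitely generated,
\item $(a,b)$ is unimodular, with $b \neq 0$, and
\item $\alpha \in U \cap (a + bR)$.
\end{itemize}
Then, for infinitely many rational primes~$p$, there are a prime $\Ig$ with $K_\Ig = \QQ_p$ and an element $g \in (a + bA) \cap U$, such that $g$ is prime outside~$T$, at~$\Ig$, and $g/\alpha$ is an $m$th power in~$K_T$.
\end{lem}

\begin{proof}
Let $T'$ consist of $T$ and the places that divide~$b$. For $v \in T$, take $\delta_v = \alpha_v$, and take $V_v \subseteq (K_v^\times)^m$ so small that $\alpha \prod_{v \in T} V_v \subseteq U \cap (a + bR)$. For $v \in T' \smallsetminus T$, take $\delta_v = a$ and $V_v = 1 + b\ints_v$. By Chebotarev's Theorem, Lemma~\ref{Dirichlet} applies to infinitely many primes~$\Ig$ that are unramified and of degree one over~$\QQ$. By~\eqref{Member}, the resulting element~$g$ satisfies $(g-a)/b \in A$.
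\end{proof}

\begin{cor} \label{PrimeInA}
For any~$A$, and any unimodular pair $(a,b)$ with $b \neq 0$, the set $a + bA$ contains a unit or a prime element of~$A$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{FirstPrime} to a subring~$A'$ as in Remark~\ref{FinGen} over which $(a,b)$ is unimodular. The resulting~$g$ generates a prime ideal or the unit ideal of~$\widetilde A$, and $1 = gr + s$ for some $r \in A$ and $s \in f\widetilde A$. If $z \in \widetilde A$ and $gz \in A$, then $z = r(gz) + sz \in A$. Thus $gA = A \cap g\widetilde A$ is a prime ideal or the unit ideal.
\end{proof}

The second prime must also control the order of the first.

\begin{lem} \label{SecondPrime}
In the setting of Lemma~\ref{Dirichlet}, suppose
\begin{itemize}
\item $h$ is a positive integer,
\item $g \in K^\times$ is a unit outside~$T'$,
\item $\ord_\Ig g = 1$ for some prime $\Ig \nmid h$, and
\item $\prod_{v \in T'} (g,\delta_v)_v = 1$.
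\end{itemize}
Then there is an element~$d$ that is prime outside~$T'$, at some~$\Id$, such that $d \in \delta_v V_v$ for all $v \in T'$, and the multiplicative order of~$g$ modulo~$\Id$ is relatively prime to~$h$.
\end{lem}

\begin{proof}
Let $H$ and $\sigma$ be as in Lemma~\ref{Dirichlet}. The last hypothesis says that $\sigma$ fixes~$g^{1/m}$.

\step{1}{We modify~$\sigma$.}
The elements of $\Gal(K^{\mathrm{ab}}/K)$ that agree with~$\sigma$ on $H(g^{1/m})$ form a set of positive Haar measure. For a prime number~$\ell$, the elements that fix all roots of unity of $\ell$-power order form a closed subgroup of infinite index, which has measure zero. So we can find $\tau$ in the first set, and $t \ge 1$, such that $\tau$ moves some $\ell^t$th root of unity, for each prime $\ell \mid h$. Let
$$ N = h^t, \qquad F = H(\zeta_N), \qquad L = K(\theta), \quad \text{where $\theta^N = g$.} $$

\step{2}{We have $L \cap F \subseteq K(g^{1/m})$.}
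By Eisenstein's criterion, $L/K$ has degree~$N$ and is totally ramified at~$\Ig$. Since $\Ig \nmid N$, every $N$th root of unity in~$L$ generates an extension that is unramified at~$\Ig$, and therefore lies in~$K$.

Let $L_0 = L \cap F$ and $s = [L_0:K]$. The norm of~$\theta$ from $L$ to~$L_0$ is $\theta^{N/s}$ times an $N$th root of unity. That root of unity is in~$L$, and hence in~$K$. So $L_0$ contains the root $\theta^{N/s}$ of the irreducible polynomial $X^s - g$, and is generated by it. Because $L_0/K$ is Galois, $L_0$ contains a primitive $s$th root of unity, which again must lie in~$K$. Thus $s \mid m$, and $L_0 \subseteq K(g^{1/m})$.

\step{3}{We choose~$\Id$.}
By Step~2, $\tau$ is trivial on $L \cap F$, so $\tau|_F$ extends to an element of $\Gal(LF/L)$. By Chebotarev's Theorem over~$L$, this extension is the Frobenius element of infinitely many primes of~$L$ of absolute degree one. Choose one that lies over a prime $\Id \notin T'$ of~$K$ with $\Id \nmid N$.

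The Frobenius element of~$\Id$ in $F/K$ is~$\tau|_F$. Since $\tau|_H = \sigma|_H$, Lemma~\ref{Dirichlet} provides~$d$. For each prime $\ell \mid h$, Step~1 shows that $\ell^t$ does not divide $\#(\ints/\Id)^\times$, so the $\ell$-part of this number divides~$N$. But $g$ is an $N$th power modulo~$\Id$, because $\Id$ has a prime of degree one above it in~$L$. So the order of~$g$ is not divisible by~$\ell$.
\end{proof}

\subsection{Admissible pairs}
For the rest of this section, $A$ is finitely generated.

\begin{defn} \label{AdmDefn}
A unimodular pair $(a,b)$ is \emph{admissible} if $b \ne 0$ and there exist $\alpha \in U \cap (a + bR)$ and $\beta \in U$, such that
$$ \hs\alpha\beta = \hs\alpha b \leg ab .$$
\end{defn}

All of our upper bounds that use arithmetic rest on the following result.

\begin{prop} \label{TwoPrimes}
If $(a,b)$ is admissible, then there exist $g \in a + bA$ and a rational prime~$p$, such that:
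\begin{enumerate}
\item \label{TwoPrimes-padic}
there is an embedding $A \hookrightarrow \ZZ_p$ that induces $A/g^iA \cong \ZZ/p^i\ZZ$ for all~$i$, and
\item \label{TwoPrimes-d}
for every $e \ge 1$, there exist a nonzero $d \in A$ and an odd integer $k \ge 1$, with
$$ d \equiv b \mod g^e, \qquad g^k \equiv a \mod b, \qquad g^k \equiv 1 \mod d .$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha,\beta$ be as in Definition~\ref{AdmDefn}, and let $h = 2 \cdot \#(A/bA)^\times$. Take $g$ and~$\Ig$ from Lemma~\ref{FirstPrime}, with $p \nmid h$. Then $b$ is a unit at~$\Ig$, because $(g,b)$ is unimodular.

If $x \in A \cap U$ is prime outside~$T$, at~$\Ip$, then \eqref{Member} shows that
\begin{equation} \label{Principal}
x^i A = \{\, y \in A \mid \ord_\Ip y \ge i \,\} .
\end{equation}
Taking $x = g$ proves~(\ref{TwoPrimes-padic}), since $K_\Ig = \QQ_p$.

By reciprocity, and because $g/\alpha$ is an $m$th power in~$K_T$, we have
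$$ (b,g)_\Ig = \leg bg = \hs gb \leg gb = \hs\alpha b \leg ab = \hs\alpha\beta = \hs g\beta .$$
That is, $\hs g\beta \, (g,b)_\Ig = 1$. So Lemma~\ref{SecondPrime} applies with $T' = T \cup \{\Ig\}$ and $\delta = (\beta,b)$. We take $V_\Ig = 1 + p^e\ZZ_p$, and take the other~$V_v$ so small that $\beta\prod_{v \in T} V_v \subseteq U$.

The resulting element~$d$ belongs to $A \cap U$, is prime outside~$T$, at~$\Id$, and satisfies $d \equiv b \mod g^e$. The order~$h'$ of~$g$ modulo~$\Id$ is relatively prime to~$h$, so there is a positive integer~$k$ that is divisible by~$h'$ and congruent to~$1$ modulo~$h$. Then $k$ is odd, and $g^k \equiv g \equiv a \mod b$. Finally, $g^k \equiv 1 \mod d$, by \eqref{Principal} with $x = d$.
\end{proof}

\begin{cor} \label{Five}
Assume $A$ has infinitely many units. If the first row of $M \in \SL(2,A)$ is admissible, then $M \in \EE_{21}\EE_{12}\EE_{21}\EE_{12}\EE_{21}$.
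\end{cor}

\begin{proof}
Let $(a,b)$ be the first row, let $g$ and~$p$ be as in Proposition~\ref{TwoPrimes}, and let $u$ be a unit of infinite order. Every infinite closed subgroup of~$\ZZ_p^\times$ is open, so the closure of the group generated by~$u$ contains $1 + p^e\ZZ_p$, for some $e \ge 1$. Choose $d$ and~$k$ for this~$e$. Then $b/d \in 1 + p^e\ZZ_p$, so there is an integer~$j$ with $u^j d \equiv b \mod g^k$. Now apply Lemma~\ref{Chains}(\ref{Chains-5}), with $a' = g^k$ and $b' = u^j d$.
\end{proof}

\section{The reciprocity obstruction}

It remains to decide which pairs are admissible.

\begin{lem} \label{FreePlace}
If $A$ is finitely generated and is not an imaginary order, then every unimodular pair $(a,b)$ with $b \neq 0$ is admissible.
\end{lem}

\begin{proof}
The set $S$ contains a place~$v$ that is not complex. Choose any $\alpha \in U \cap (a + bR)$. Since $K_v$ is a factor of~$R$ in which $b$ is invertible, we may change $\alpha_v$ to any element of~$K_v^\times$. Arrange that $(\alpha_v,K_v^\times)_v = \mu$. Then $\hs\alpha U = \mu$.
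\end{proof}

\subsection{A Mennicke symbol}

\begin{assump}
From here through Lemma~\ref{Deep}, $A$ is an imaginary order, and $\nu = \nu(A)$. Because Hilbert symbols of units are trivial outside~$T$, the group $\nu$ is generated by $\hs UU$.
\end{assump}

\begin{defn}
For a unimodular pair $(a,b)$, define $\kappa(a,b) \in \mu/\nu$ by $\kappa(a,0) = 1$ and
$$ \kappa(a,b) = \hs\alpha b \leg ab \nu \qquad \text{if $b \neq 0$, where $\alpha \in U \cap (a + bR)$.} $$
\end{defn}

\begin{lem} \label{Mennicke}
The function $\kappa$ is well defined, and it is a Mennicke symbol. That is,
$$ \kappa(a + bx,b) = \kappa(a,b) = \kappa(a,b+ax) \quad\text{and}\quad \kappa(a,bb') = \kappa(a,b)\,\kappa(a,b') ,$$
whenever $(a,b)$ and $(a,b')$ are unimodular and $x \in A$.
\end{lem}

\begin{proof}
The pairing $\hs{\ }{\ }$ is a product of pairings $\hs{\ }{\ }_i$, one for each local factor~$R_i$ of~$R$, and $\hs{R_i^\times}{R_i^\times}_i \subseteq \nu$.

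\step{1}{Independence of~$\alpha$.}
The ratio of two choices of~$\alpha$ is a unit of the form $1 + bx$, with $x \in R$. We show $\hs{1+bx}{b}_i \in \nu$. This is clear if $b$ is a unit in~$R_i$, so suppose it is not. If $x$ is a unit in~$R_i$, then the relation $\hs{1+bx}{-bx}_i = 1$ gives
$$ \hs{1+bx}{b}_i = \hs{1+bx}{-x}_i^{-1} \in \nu .$$
If $x$ is not a unit, then $1 + bx = (1+b)(1+bx')$, where $x' = (x-1)/(1+b)$ is a unit, and the previous case applies to both factors.

\step{2}{We have $\kappa(a,b) = \kappa(b,a)$.}
If one entry is~$0$, then the other is a unit of~$A$, and both sides are~$1$. Otherwise, choose $\alpha \in U \cap (a + bR)$ and $\beta \in U \cap (b + aR)$. By~\eqref{Recip},
$$ \kappa(a,b)\,\kappa(b,a)^{-1} = \hs\alpha b \hs a\beta \hs ab^{-1} \nu .$$
In a factor $R_i$ where $a$ is a unit, we may take $\alpha = a$, and the contribution is $\hs a\beta_i \in \nu$. In any other factor, $b$ is a unit. There we may take $\beta = b$, and the contribution is $\hs\alpha b_i \in \nu$.

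\step{3}{The identities.}
The first is immediate from the definition, and the second follows by Step~2. If $bb' \neq 0$, the third follows by using one $\alpha \in U \cap (a + bb'R)$ for all three terms. If $bb' = 0$, then $a$ is a unit, and all three terms are~$1$, by Step~2.
\end{proof}

\begin{lem} \label{MakeAdm}
Suppose $\kappa(a,b) = 1$.
\begin{enumerate}
\item \label{MakeAdm-triv}
If $\nu = 1$ and $b \neq 0$, then $(a,b)$ is admissible.
\item \label{MakeAdm-one}
In any case, $(a,b + ay)$ is admissible for some $y \in A$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{MakeAdm-triv}) Take $\beta = 1$.

(\ref{MakeAdm-one}) By Lemmas~\ref{Stable}(\ref{Stable-1}) and~\ref{Mennicke}, we may replace $b$ with an element of $b + aA$ that is invertible modulo~$f$. Then $b \in U$, so $a + bR = R$, and every $\alpha \in U$ is allowed in Definition~\ref{AdmDefn}. Since $\kappa(a,b) = 1$, we have $\hs\alpha b \leg ab \in \nu$ for each such~$\alpha$. So it suffices to find $\alpha \in U$ with $\hs\alpha U = \nu$.

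The group $\nu$ is cyclic and is generated by $\hs UU$. Hence, for each prime $\ell \mid \#\nu$, there is $\alpha_\ell \in U$ such that $\hs{\alpha_\ell}U$ contains the Sylow $\ell$-subgroup of~$\nu$. After replacing $\alpha_\ell$ with a power, we may assume it equals that subgroup. Take $\alpha = \prod_\ell \alpha_\ell$.
\end{proof}

\subsection{Matrices that need six factors}

\begin{lem} \label{Deep}
For every $\zeta \in \mu$, there is a matrix $M = \smat abcd \in \SL(2,A)$ with $\kappa(a,b) = \zeta\nu$, such that if $\zeta \neq 1$, then $M$ is not a product of five elementary matrices.
\end{lem}

\begin{proof}
Choose $e \ge 1$ so large that every element of $1 + f^e\ints$ is an $m$th power in~$K_T$. Such an element pairs trivially with~$K_T^\times$.

\step{1}{Construction.}
Let $b = f^e p$, where $p \nmid f$ is a rational prime that is unramified in~$K$, and let $\Iq$ be a prime above~$p$. Choose $a \in 1 + f^e\ints$, such that $a$ is congruent to~$1$ modulo the other primes above~$p$, is a unit at~$\Iq$, and satisfies $(a,b)_\Iq = \zeta$. Write $ad_0 - bc_0 = 1$ in~$\ints$, and put $c = (1-a)c_0$ and $d = d_0 - bc_0$. Then $M$ has determinant~$1$ and is congruent to the identity modulo~$f^e\ints$, so $M \in \SL(2,A)$. We have $\leg ab = \zeta$, and taking $\alpha = a$ gives $\kappa(a,b) = \zeta\nu$.

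\step{2}{If $\zeta \neq 1$, then $M \notin \EE_{21}\EE_{12}\EE_{21}\EE_{12}\EE_{21}$.}
Suppose $a',b'$ are as in Lemma~\ref{Chains}(\ref{Chains-5}). Then $a' \in 1 + f^e\ints$, so \eqref{Recip} gives
$$ \zeta = \leg{a'}b = \leg b{a'} = \leg{b'}{a'} .$$
If $b' = 0$, then $a' = 1$, and the last symbol is~$1$. Otherwise, it equals $\leg{a'}{b'} = \leg1{b'} = 1$. Either way, we have a contradiction.

\step{3}{The other alternating product.}
Assume $\zeta \neq 1$. Since $\leg ba = \zeta$, the element~$a$ is not a unit, so $c \neq 0$. From $ad - bc = 1$ and $\leg{-1}a = \leg a{-1} = 1$, we obtain
$$ \leg dc = \leg ac^{-1} = \leg ca^{-1} = \leg ba = \zeta .$$
So Step~2 also applies to $\smat dcba$, and Remark~\ref{Flip} completes the proof.
\end{proof}

\subsection{Unobstructed matrices}
To carry $\kappa$ over to larger matrices, we use the universal property of Mennicke symbols.

\begin{thm}[{Bass \cite[Chap.~VI, Thm.~2.3]{Ba}, cf.\ \cite[Thm.~4.1]{BMS}}] \label{Bass}
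Let $A$ be a Noetherian domain of dimension $\le 1$, let $\kappa$ be a Mennicke symbol on the unimodular pairs of~$A$, and let $n \ge 3$. Then there is a homomorphism $\kappa_n$ on $\SL(n,A)$ that is trivial on $\Elem(n,A)$ and sends $\smat abcd \oplus I_{n-2}$ to $\kappa(a,b)$.
\end{thm}

For an imaginary order, we thus have homomorphisms $\kappa_n \colon \SL(n,A) \to \mu/\nu(A)$ for all $n \ge 2$, where $\kappa_2(M) = \kappa_3(M \oplus 1)$. They are surjective, by Lemma~\ref{Deep}. Lemma~\ref{Stable}(\ref{Stable-matrix}) shows that $\kappa_{n+1}(N \oplus 1) = \kappa_n(N)$.

\begin{defn}
A matrix $N \in \SL(n,A)$ is \emph{unobstructed} if either $A$ is not an imaginary order, or $\kappa_n(N) = 1$.
\end{defn}

Every element of $\Elem(n,A)$ is unobstructed. The property is not affected by operations, or by passing between $N$ and $N \oplus 1$. Nor is it affected by conjugating by a permutation matrix~$P$, because $P \oplus \det P$ has determinant~$1$.

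\section{The width of $\SL(2,A)$}

\begin{prop} \label{Upper2}
Assume $A$ has infinitely many units. Every unobstructed $M \in \SL(2,A)$ is a product of six elementary matrices. Five suffice unless $A$ is an imaginary order with $\nu(A) \neq 1$.
\end{prop}

\begin{proof}
We may assume $A$ is finitely generated, by Remark~\ref{FinGen}. Let $(a,b)$ be the first row of~$M$. If $b = 0$, then $a$ is a unit, and Lemma~\ref{Chains}(\ref{Chains-4}) applies with $b' = 1$. Now assume $b \neq 0$. If $A$ is not an imaginary order, or $\nu(A) = 1$, then $(a,b)$ is admissible, by Lemma~\ref{FreePlace} or~\ref{MakeAdm}(\ref{MakeAdm-triv}). In the remaining case, the first row of some $M E_{12}(y)$ is admissible, by Lemma~\ref{MakeAdm}(\ref{MakeAdm-one}). Apply Corollary~\ref{Five}.
\end{proof}

\begin{prop} \label{Lower5}
If $A$ does not satisfy $\SR_1$, then $w(2,A) \ge 5$.
\end{prop}

\begin{proof}
There is a unimodular pair $(q,b_0)$ such that $b_0$ is not congruent to a unit of~$A$ modulo~$q$. Then $q$ is neither~$0$ nor a unit. Choose $b_1$ with $b_0b_1 \equiv 1 \mod q$, and start with
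$$ M = \mat abcd = E_{12}(b_0)\,E_{21}(-b_1)\,E_{12}(b_0) \equiv \mat0{b_0}{-b_1}0 \mod q .$$
We will multiply $M$ by elementary matrices that are congruent to the identity modulo~$q$. This preserves the displayed congruence, so we always have $a \neq 1$ and $b \neq 0$.

Since $aq$ is invertible modulo $a-1$, multiplying on the right by some $E_{12}(qt)$ makes $b \equiv 1 \mod (a-1)$. Now $a - 1$ is invertible modulo~$qb$. So is $d-1$, because $d - 1 \equiv (1-a)d \mod b$. Passing to $E_{21}(qy)\,M\,E_{21}(qx)$ adds $qbx$ to~$a$ and $qby$ to~$d$. By Corollary~\ref{PrimeInA}, we may therefore assume that each of $a-1$ and $d-1$ is a unit or a prime element.

Every divisor of $a-1$ or $d-1$ is now congruent to a unit modulo~$q$, because $a \equiv d \equiv 0 \mod q$. If $M$ were a product of four elementary matrices, then Lemma~\ref{Chains}(\ref{Chains-4}) and Remark~\ref{Flip} would imply that $b$ or~$c$ is congruent to a unit modulo~$q$. Since $b \equiv b_0$ and $bc \equiv -1$, this contradicts the choice of~$b_0$.
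\end{proof}

\begin{lem} \label{NotSR1}
If $A$ is finitely generated, then it does not satisfy $\SR_1$.
\end{lem}

\begin{proof}
Under $\SR_1$, the finitely generated group $A^\times \subseteq \ints_S^\times$ would map onto every $(A/qA)^\times$. But if $q$ is a product of $s$ distinct odd rational primes that are not below any place in~$T$, then $(A/qA)^\times$ has $(\ZZ/2\ZZ)^s$ as a quotient. Here $s$ is arbitrary.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main2}]
Suppose $A$ satisfies $\SR_1$. Then Lemma~\ref{Chains}(\ref{Chains-4}), with $b'$ a unit, gives $w(2,A) \le 4$ (as in \cite{VSS}). On the other hand, $-I_2$ is not a product of three elementary matrices. Indeed, if $E_{21}(x)E_{12}(y)E_{21}(z)$ is diagonal, then $y = 0$, so the product is the identity; now use Remark~\ref{Flip}.

Suppose $A$ is an imaginary order, and $1 \neq \zeta \in \nu(A)$. The matrix~$M$ of Lemma~\ref{Deep} is unobstructed, so it belongs to $\Elem(2,A)$, by Proposition~\ref{Upper2}. Hence $w(2,A) \ge 6$, and that proposition gives equality.

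In all other cases, combine Propositions~\ref{Upper2} and~\ref{Lower5}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{MainS}]
The ring $\ints_S$ is finitely generated, so it does not satisfy $\SR_1$. It is an imaginary order exactly when every place in~$S$ is complex. In that case, $\SL(3,\ints) = \Elem(3,\ints)$ \cite[Cor.~4.3]{BMS}, and $\kappa_3$ is surjective, so $\nu(\ints) = \mu \neq 1$. Thus, in both cases, every matrix is unobstructed. Apply Proposition~\ref{Upper2} and Theorem~\ref{Main2}.
\end{proof}

\begin{eg}
Passing to a smaller order can \emph{decrease} the width. Let $K$ be totally imaginary, of degree $\ge 4$, with $\mu = \{\pm1\}$, and let $A = \ZZ + 8\ints$ and $f = 8$. Every unit of $A_f$ is the product of an element of~$\ZZ_2^\times$ and a square. For $x,y \in \ZZ_2^\times$, we have $\prod_{v \mid 2}(x,y)_v = (x,y)_{\QQ_2}^{[K:\QQ]} = 1$. So $\nu(A) = 1$. Hence $w(2,A) = 5$, whereas $w(2,\ints) = 6$.
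\end{eg}

\section{The width of $\SL(n,A)$ for $n \ge 3$}

\subsection{The case $n = 3$}
There may now be no unit of infinite order. The powers of a $2 \times 2$ matrix take its place.

\begin{lem} \label{Powers}
Assume $A$ is finitely generated and $(a,b)$ is admissible. Then there exist $a',b',y_1,y_2 \in A$, such that
\begin{itemize}
\item $a' \equiv a \mod b$ and $b' \equiv (y_1y_2)^2 b \mod a'$, and
\item $a' \equiv 1 \mod b'$, \ $a' \equiv 1 \mod y_1$, and $a' \equiv -1 \mod y_2$.
\end{itemize}
\end{lem}

\begin{proof}
Take $g$, $d$, and $k = 2j+1$ from Proposition~\ref{TwoPrimes}, with $e = 1$, and put $c = (g^k-1)/d$. Then $bc \equiv dc \equiv -1 \mod g$, so there is a matrix $X = \smat gbc* \in \SL(2,A)$. Let $t$ be its trace, and define $u_0 = 0$, $u_1 = 1$, and $u_{i+1} = tu_i - u_{i-1}$. The Cayley--Hamilton Theorem gives
$$ X^i = u_iX - u_{i-1}I \qquad\text{and}\qquad X^{-i} = u_{i+1}I - u_iX .$$
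Put $y_1 = u_{j+1} + u_j$ and $y_2 = u_{j+1} - u_j$. Then
$$ X^{j+1} - X^{-j} = y_1(X - I) \qquad\text{and}\qquad X^{j+1} + X^{-j} = y_2(X + I) ,$$
so $X^k \equiv I \mod y_1$ and $X^k \equiv -I \mod y_2$. Expanding $X^{j+1}X^j$ shows that $u_k = u_{j+1}^2 - u_j^2 = y_1y_2$. Thus
$$ X^k = \mat{a'}{y_1y_2b}{y_1y_2c}{*} ,$$
for some~$a'$ with $a' \equiv 1 \mod y_1$ and $a' \equiv -1 \mod y_2$.

Since $X$ is triangular modulo~$b$ and modulo~$c$, we have $a' \equiv g^k \equiv a \mod b$ and $a' \equiv g^k \equiv 1 \mod c$. Write $a' = 1 + cb'$. Modulo~$a'$, we have $cb' \equiv -1$, and $\det X^k = 1$ gives $c\,(y_1y_2)^2 b \equiv -1$. So $b' \equiv (y_1y_2)^2b \mod a'$.
\end{proof}

\begin{lem} \label{Swindle}
Suppose $a \equiv \pm1 \mod t$, and let $D = \smat a001$. Then there exist $P \in \EE_{12}\EE_{21}\EE_{12}$ and $Q \in \EE_{21}\EE_{12}\EE_{21}$, such that $PD = DQ$ and $P \equiv \smat{t^2}0{*}{*} \mod a$.
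\end{lem}

\begin{proof}
Write $a = \varepsilon + st$, with $\varepsilon = \pm1$, and put $z = s + \varepsilon t$. Take
\begin{align*}
P &= E_{12}(\varepsilon t)\,E_{21}(z)\,E_{12}(s) = \mat{\varepsilon a + t^2}{\varepsilon az}{z}{1 + sz} , \\
Q &= E_{21}(\varepsilon s)\,E_{12}(\varepsilon z)\,E_{21}(t) = \mat{\varepsilon a + t^2}{\varepsilon z}{az}{1 + sz} . \qedhere
\end{align*}
\end{proof}

\begin{prop} \label{Upper3}
Every unobstructed $N \in \SL(3,A)$ is a product of $21$ elementary matrices. If $A$ is not an imaginary order, then $20$ suffice.
\end{prop}

\begin{proof}
We may assume $A$ is finitely generated. We keep track of only the first two rows, and we embed $\SL(2,A)$ in the top left corner.

\step{1}{Reduction to a pair.}
By Lemma~\ref{Stable}(\ref{Stable-vector}), there is a product~$C$ of three elementary matrices such that the $(2,2)$ entry of $NC$ is~$1$. For suitable $V \in \EE_{21}\EE_{23}$ and $L \in \EE_{12}$, the first two rows of $LNCV$ are
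$$ \begin{bmatrix} a & 0 & b \\ 0 & 1 & 0 \end{bmatrix} .$$
One more row operation and a permutation of the coordinates would produce $\smat ab{*}{*} \oplus 1$. So $\kappa(a,b) = 1$ if $A$ is an imaginary order. In that case, multiplying on the right by some $Y \in \EE_{13}$ makes $(a,b)$ admissible, by Lemma~\ref{MakeAdm}(\ref{MakeAdm-one}).

If $A$ is not an imaginary order and $b \ne 0$, then $(a,b)$ is already admissible, and we take $Y = I$. If it is not an imaginary order and $b = 0$, then three column operations make the first row $(1,0,0)$, and $N$ is a product of $6 + 3 + 2$ elementary matrices. We may disregard this case.

\step{2}{Reduction of the pair.}
Let $a',b',y_1,y_2$ be as in Lemma~\ref{Powers}. Multiplying on the right by some $Z \in \EE_{31}$ changes $a$ to~$a'$. Apply Lemma~\ref{Swindle} to $a'$, with $t = y_1$ and with $t = y_2$, and multiply the results. For $D = \smat{a'}001$, this yields
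$$ P \in \EE_{12}\EE_{21}\EE_{12}\EE_{21}\EE_{12} \quad\text{and}\quad Q \in \EE_{21}\EE_{12}\EE_{21}\EE_{12}\EE_{21} ,$$
such that $PDQ^{-1} = D$ and $P_{11} \equiv (y_1y_2)^2 \mod a'$. Multiplying on the left by~$P$ and on the right by~$Q^{-1}$ gives the first two rows
$$ \begin{bmatrix} a' & 0 & P_{11}b \\ 0 & 1 & P_{21}b \end{bmatrix} .$$
Since $P_{11}b \equiv b' \mod a'$, some $W \in \EE_{13}\EE_{23}$ changes the last column to $(b',0)^{\mathsf T}$. Since $a' \equiv 1 \mod b'$, some $W' \in \EE_{31}\EE_{13}$ then changes the first row to $(1,0,0)$. Therefore
$$ (PL) \, N \, (C\,V\,Y\,Z\,Q^{-1}\,W\,W') \in \EE_{31}\EE_{32} .$$

\step{3}{Counting.}
The factor~$L$ is absorbed by the last factor of~$P$, so $PL$ is a product of five elementary matrices.

The factor $V$ can also be absorbed. The abelian group $\EE_{21}\EE_{23}$ is normalized by $\EE_{13}$ and~$\EE_{31}$, so $VYZ = YZ\,E_{23}(x)\,E_{21}(x')$, for some $x,x' \in A$. The matrix $E_{21}(x')$ merges with the first factor of~$Q^{-1}$. The group $\EE_{13}\EE_{23}$ is normalized by $\EE_{12}$ and~$\EE_{21}$, so $E_{23}(x)$ can be moved to the right and merged with~$W$. Hence the multiplier on the right of~$N$ is a product of $3 + 1 + 1 + 5 + 2 + 2 = 14$ elementary matrices.

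The total is $5 + 14 + 2 = 21$, or $20$ if $Y = I$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main3}(\ref{Main3-explicit})]
By Lemma~\ref{Stable}(\ref{Stable-matrix}), an unobstructed $n \times n$ matrix is reduced to an unobstructed $3 \times 3$ matrix by
$$ \sum_{i=4}^n (3i-2) = \tfrac12(3n^2-n) - 12 $$
operations. Now apply Proposition~\ref{Upper3}. If $A$ has infinitely many units, use seven more operations to reach a $2 \times 2$ matrix, and apply Proposition~\ref{Upper2} instead.
\end{proof}

In particular, the unobstructed matrices are exactly the elements of $\Elem(n,A)$. Hence:

\begin{cor} \label{Index}
Assume either that $n \ge 3$, or that $n = 2$ and $A$ has infinitely many units. If $A$ is an imaginary order, then $\kappa_n$ induces an isomorphism $\SL(n,A)/\Elem(n,A) \cong \mu/\nu(A)$. Otherwise, $\SL(n,A) = \Elem(n,A)$.
\end{cor}

\subsection{Large $n$}
One third of the leading term $\frac32n^2$ is spent on creating pivots, one column at a time. We save almost all of this by treating many columns at once.

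\begin{lem} \label{Packing}
For each $s \ge 1$, there is a list of $\le \frac s2\lceil\log_2 s\rceil$ transpositions of $\{1,\ldots,s\}$, such that every subset is carried to an initial segment by applying some sublist, in order.
\end{lem}

\begin{proof}
Begin with $(1\ 2)$, $(3\ 4)$, \dots. Using these, we can arrange that the subset has either the same number of odd and even elements, or one more odd than even. Continue, by induction, with a list for the odd positions and a list for the even positions. The recursion has $\lceil\log_2 s\rceil$ levels, and each uses $\le s/2$ transpositions.
\end{proof}

\begin{notation}
Call an $n \times h$ matrix \emph{unimodular} if it has rank~$h$ modulo every maximal ideal. For $n \ge h+2$, let $\rho(n,h)$ be the least nonnegative integer such that every unimodular $n \times h$ matrix, over every~$A$, can be brought to $\left[\begin{smallmatrix} I_h \\ 0 \end{smallmatrix}\right]$ by $\le nh + \rho(n,h)$ row operations. All implied constants below are absolute.
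\end{notation}

\begin{lem} \label{Rho} We have:
\begin{enumerate}
\item \label{Rho-1}
$\rho(n,1) \le n$;
\item \label{Rho-add}
$\rho(n,h+h') \le \rho(n,h) + \rho(n-h,h')$, if $n \ge h + h' + 2$;
\item \label{Rho-pack}
$\rho(n,h) \le \rho(2h,h) + O(n\log n)$, if $h \ge 2$ and $n \ge 2h$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{Rho-1}) Apply Lemma~\ref{Stable}(\ref{Stable-vector}), and then clear the column.

(\ref{Rho-add}) Reduce the first $h$ columns. The lower right $(n-h) \times h'$ block is then unimodular. Reduce it, and clear the block above it with $hh'$ operations. The main terms add up to $nh + (n-h)h' + hh' = n(h+h')$.

(\ref{Rho-pack}) The matrix $E_{ij}(x)E_{ji}(-x)E_{ij}(x)$ is the identity for $x = 0$, and for $x = 1$ it interchanges rows $i$ and~$j$, up to sign. So $\le 3h$ operations arrange that the top $h \times h$ minor~$\Delta$ is nonzero.

Only finitely many maximal ideals~$\Imax$ contain~$\Delta$. For each of them, choose $\le h$ of the last $n-h$ rows that, together with the first $h$ rows, have rank~$h$ modulo~$\Imax$. Apply Lemma~\ref{Packing} to the last $n-h$ positions. For each transposition $(i\ j)$ in the list, multiply by $E_{ij}(x)E_{ji}(-x)E_{ij}(x)$. Here we use the Chinese Remainder Theorem to make $x$ congruent to $1$ or~$0$ modulo each~$\Imax$, according to whether or not the transposition is in the sublist for~$\Imax$.

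This takes $O(n \log n)$ operations and does not alter the first $h$ rows. The top $2h \times h$ block now has rank~$h$ modulo every maximal ideal, whether or not it contains~$\Delta$. Reduce this block with $2h^2 + \rho(2h,h)$ operations, and clear the remaining rows with $(n-2h)h$ operations.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Main3}(\ref{Main3-asymp})]
The group $\Elem(n,A)$ contains $\SL(n,\ZZ)$, which is Zariski dense in $\SL_n$. The products of $r$ elementary matrices lie in finitely many polynomial images of affine $r$-space. So $w(n,A) \ge \dim \SL_n = n^2-1$.

For the upper bound, Lemma~\ref{Rho} gives $\rho(4,2) \le 7$ and, for $h \ge 2$,
$$ \rho(4h,2h) \le \rho(4h,h) + \rho(3h,h) \le 2\rho(2h,h) + O(h\log h) .$$
Hence $\rho(2h,h) = O(h\log^2h)$ when $h \ge 2$ is a power of~$2$. Given $n \ge 5$, let $h$ be the largest power of~$2$ with $2h \le n$. Then $3 \le n-h < 3n/4$, and
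$$ \rho(n,n-2) \le \rho(n,h) + \rho(n-h,n-h-2) \le O(n\log^2n) + \rho(n-h,n-h-2) .$$
Summing a geometric series, we conclude that $\rho(n,n-2) = O(n\log^2n)$.

Now let $N \in \Elem(n,A)$. Reduce its first $n-2$ columns with $n(n-2) + \rho(n,n-2)$ row operations. Then $2(n-2)$ column operations give $I_{n-2} \oplus M$, where $M \in \SL(2,A)$ is unobstructed. By Proposition~\ref{Upper3}, applied to $1 \oplus M$, we obtain
$$ w(n,A) \le n^2 - 4 + \rho(n,n-2) + 21 = n^2 + O(n\log^2n) . \qedhere $$
\end{proof}

\end{document}
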